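\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\Rs}{\mathsf{R}}
\newcommand{\mf}{\mathfrak}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\gl}{\operatorname{glue}}
\newcommand{\wri}{\operatorname{wr}}
\newcommand{\Lo}{\otimes^{\mathbf L}}

\title{Odd polynomials and the Gukov--Walcher conjecture}
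\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gukov and Walcher conjectured that the orthogonal knot homologies have a triply graded large rank limit, called Kauffman homology, which contains HOMFLY-PT homology and is symmetric under $q\mapsto q^{-1}$. We describe the limit of the Khovanov--Rozansky $\mf{so}_{2N+2}$ homologies by modules over skew polynomial rings, and use this description to prove the containment and disprove the symmetry. For every knot, Kauffman homology carries a differential whose homology is reduced HOMFLY-PT homology. For the $(3,4)$ torus knot, Kauffman homology is nonzero in degree $a^7q$ and zero in degree $a^7q^{-1}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%#####################################################################
\section{Introduction}
%#####################################################################

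Knot homology theories come in families, and much of their structure becomes visible only when the rank of the underlying Lie algebra tends to infinity. The $\mf{sl}_n$ homologies of Khovanov and Rozansky \cite{KR1} stabilize to the triply graded HOMFLY-PT homology \cite{KR2,Kh,Ra}. Dunfield, Gukov and Rasmussen predicted that this limit has a symmetry inverting $q$, which none of the $\mf{sl}_n$ theories has \cite{DGR}. That prediction is now a theorem \cite{OR,GHM}.

The orthogonal and symplectic invariants are unified by a second two-variable polynomial, due to Kauffman \cite{Ka}. In 2005 Gukov and Walcher proposed a parallel picture for it \cite[Section 6]{GW}. The orthogonal homologies should stabilize to a triply graded \emph{Kauffman homology}. This theory should contain HOMFLY-PT homology, as the homology of a ``universal'' differential preserving the $a$-grading. It should also have an involution exchanging the degrees $a^iq^j$ and $a^iq^{-j}$, lifting the duality between orthogonal and symplectic groups. Khovanov and Rozansky then constructed the $\mf{so}_{2N+2}$ complexes from the potential $xy^2+x^{2N+1}$. They proved invariance under the first two Reidemeister moves and conjectured it for the third \cite{KR3}.

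In this article we decide both structural predictions of Gukov and Walcher for the limit of these complexes. The containment holds and the symmetry fails.

\subsubsection*{Odd polynomials and orthogonal link homology}

Our tool comes from the odd categorification program. Ellis, Khovanov and Lauda developed the theory of odd symmetric polynomials in anticommuting variables \cite{EKL}. Ellis and Lauda built an odd categorification of quantum $\mf{sl}_2$ on it, and argued that its higher rank link homologies should be attached to the orthogonal algebras $\mf{so}_{2n+1}$ and not to $\mf{sl}_n$ \cite{EL}. Later Khovanov, Putyra and Vaz tried to define an odd HOMFLY-PT homology from bimodules over skew polynomials, and found that the braid relation fails \cite{KPV}.

Skew polynomials do lead to an orthogonal theory, through the even orthogonal algebras. To a four-valent vertex we attach the quotient of the skew polynomial ring in four variables by the odd elementary symmetric polynomials $e_1,e_3$. The quotient in six variables by $e_1,e_3,e_5$ controls the third Reidemeister move. Since we know of no published definition of Kauffman homology, Sections \ref{sec-prelim}--\ref{sec-kauffman} lay the groundwork in this language. They attach to each knot $L$ a finite-dimensional space $\Hc(L)$, graded by monomials in $a,q,t$. For $N\gg0$ the substitution $a=q^{2N+1}$ turns it into the reduced homology of the Khovanov--Rozansky $\mf{so}_{2N+2}$ complex. This property determines $\Hc(L)$.

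\subsubsection*{Kauffman homology contains HOMFLY-PT homology}

The first main theorem (Theorem \ref{thm-homfly}) gives, for every knot $L$, a differential
\[
\partial=\partial_1+\partial_2+\cdots \quad\text{on } \Hc(L),\qquad \deg\partial_r=q^{-2r}t^{-1},
\]
whose homology is the reduced HOMFLY-PT homology of $L$, with its $a$- and $t$-gradings. The reason is that a skew polynomial ring is a matrix algebra away from the coordinate hyperplanes. There the odd theory turns into the theory of ordinary Soergel bimodules.

\subsubsection*{Kauffman homology is not symmetric}

The second main theorem (Theorem \ref{thm-asym}) says that for the positive $(3,4)$ torus knot
\[
\Hc(T_{3,4})_{a^7q^{-1}}=0,\qquad \Hc(T_{3,4})_{a^7q}\neq0 .
\]
So the conjectured involution does not exist, whatever it is allowed to do to the $t$-grading. The two theorems are linked. The vanishing comes from $\mf{so}_4=\mf{sl}_2\oplus\mf{sl}_2$, and the nonvanishing is then forced by $\partial$. The same example shows that the higher terms of $\partial$ cannot be omitted.

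We do not identify the $q$-grading of HOMFLY-PT homology inside $\Hc$. We also do not treat the symplectic and odd orthogonal differentials proposed in \cite{GW}.

\subsubsection*{Earlier ideas used here}

The three-term crossing complex is due to Khovanov and Rozansky \cite{KR3}, and the graph relations that we lift are those of Kauffman and Vogel \cite{KV}. Varying the potential and localizing at a critical point are techniques from \cite{Go,Ra,RW}. The counterexample was suggested by a Koszul model for stable torus knot homology in the style of \cite{GOR}, although no such model enters the proof.

%#####################################################################
\section{Preliminaries}\label{sec-prelim}
%#####################################################################

\subsection{Conventions}

We work over $\Q$ with bigraded vector spaces. Degrees are written as monomials $a^iq^j$, and $a^iq^jV$ is $V$ with all degrees multiplied by $a^iq^j$. The \emph{parity} of this degree is $i+j$ modulo $2$, and tensor products obey the sign rule for parity. Morphisms preserve degrees. Chain complexes of such objects have a third grading $t$, which the differential lowers by one. We write $[n]=(q^n-q^{-n})/(q-q^{-1})$.

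A \emph{brick} is an object with endomorphism ring $\Q$. Consider finite direct sums of pairwise non-isomorphic bricks. Recording the scalar matrix between the copies of a brick $B$ defines a functor $\mu_B$ to vector spaces. By Gaussian elimination \cite{BN}, a bounded complex $C$ is homotopy equivalent to a minimal complex in which $B$ has multiplicity space $H(\mu_BC)$.

\subsection{Skew polynomials and odd symmetric polynomials}

For a finite set $I$ of \emph{legs}, let
\[
R=R_I=\Q\langle\xi_i: i\in I\rangle/(\xi_i\xi_j+\xi_j\xi_i: i\ne j),\qquad \deg\xi_i=q .
\]
The \emph{dots} $x_i=\xi_i^2$ are central. Supports and localizations of modules are taken over the polynomial ring in the dots.

The \emph{arc} $K=K_{ij}$ is the module $R_{\{i,j\}}/R_{\{i,j\}}(\xi_i-\xi_j)$. It has basis $\xi_i^k\cdot 1$ and is killed by $x_i+x_j$. A perfect matching of $2n$ legs gives a tensor product of arcs, which we also call a \emph{matching}. It has Hilbert series $(1-q)^{-n}$. It is free of rank $2^n$ over its \emph{plane}, defined by $x_i+x_j=0$ for each pair. Over the function field of the plane, $R$ is central simple of dimension $4^n$ and the matching is its simple module.

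A module is \emph{pure} if all of its associated primes are planes. Iterated extensions of shifted matchings are pure, and so are their submodules. A map out of a pure module is injective if it is injective at the generic point of every plane. A module is \emph{admissible} if it is killed by $\sum_ix_i^{2j+1}$ for all $j\ge0$.

For $I=\{1,\dots,2n\}$ put $u_i=(-1)^{i-1}\xi_i$. The odd elementary symmetric polynomials are $e_k=\sum_{i_1<\dots<i_k}u_{i_1}\cdots u_{i_k}$. Those with $k$ odd commute with one another \cite[Lemma 2.3]{EKL}. We call a vector \emph{distinguished} if they all kill it, and set
\[
Y_n=R/(Re_1+Re_3+\dots+Re_{2n-1}).
\]

\begin{lem}\label{lem-Y}\hfill
\begin{enumerate}
\item Being distinguished depends only on the cyclic order of the legs.
\item $Y_n$ has Hilbert series $(1-q)^{-2n}\prod_{k=1}^n(1-q^{2k-1})$. It has no nonzero submodule of Krull dimension less than $n$.
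\item A tensor product of distinguished vectors is distinguished. If $v\in B$ is distinguished, so is its image in the $R_{\{3,\dots,2n\}}$-module $B/(\xi_1-\xi_2)B$.
\end{enumerate}
\end{lem}

\begin{proof}
A product of an odd number of distinct variables is unchanged by cyclic permutation. So rotating the legs sends $e_k$ to $-e_k$ for $k$ odd, which gives (1).

Consider the products $\xi^\alpha\,(e_2^{m_2}e_4^{m_4}\cdots)(e_1^{m_1}e_3^{m_3}\cdots)$ with $\alpha_i\le 2n-i$. Modulo $2$ they form Artin's basis of a polynomial ring, so they form a basis of $R$. Hence $R$ is a free right $\Q[e_1,e_3,\dots]$-module, and $Y_n$ has a Koszul resolution of length $n$. This gives (2).

Split the legs into an initial and a final segment of even size. Then $e_k=\sum e'_ie''_{k-i}$, which proves the first part of (3). If the initial segment is $\{1,2\}$, then $e'_2e'_1=-e'_1e'_2$, so $e_2'$ acts on $B/e_1'B$. There $e''_kv=-e'_2e''_{k-2}v$ for $k$ odd, and this vanishes by induction.
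\end{proof}

Put $X=q^{-1}Y_2$, with generator $v$, and $Y=q^{-3}Y_3$. Four legs have two planar matchings and one crossing matching $K_\times$.

\begin{lem}\label{lem-X}
For each planar matching $K$ of four legs there are maps $\iota_K\colon qK\to X$ and $\rho_K\colon X\to q^{-1}K$ with $\rho_K(v)=1$. If $K'$ is the other planar matching, then
\begin{equation}\label{eq-crossing}
qK\xrightarrow{\ \iota_K\ }X\xrightarrow{\ \rho_{K'}\ }q^{-1}K'
\end{equation}
is a complex whose only homology is $K_\times$, in the middle. Moreover
\begin{equation}\label{eq-dots}
\iota_K\rho_K+\iota_{K'}\rho_{K'}=x_1+x_3,\qquad \rho_K\iota_K=x_1+x_3 .
\end{equation}
The module $X$ is pure and admissible.
\end{lem}

\begin{proof}
The maps $\rho$ exist by Lemma \ref{lem-Y}. Let $K=K_{14}\otimes K_{23}$. Eliminating $u_4$ and expanding gives
\[
e_3\equiv(u_2+u_3)(u_1-u_3)(u_1+u_2)\pmod{Re_1}.
\]
The kernel of $\rho_{K'}$ is generated by $v'=(u_1+u_2)v=-(u_3+u_4)v$. Since $e_1^2v=0$, we have $(u_1-u_3)v'=(u_4-u_2)v'$. Call this vector $v''$. It is killed by $u_2+u_3$, by the congruence, and by $u_1+u_4$, by the congruence rotated twice. So $Rv'/Rv''$ is a quotient of $K_\times$, and $\iota_K(1)=v''$ defines a map. As $X$ has Hilbert series $(q^{-1}+1+q)/(1-q)^2$, there are no further relations.

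By rotation we may take $\iota_{K'}(1)=(u_3-u_1)(u_2+u_3)v$. Its sum with $v''$ is $(x_1+x_3)v$, which gives the first equation in \eqref{eq-dots}. The second follows by composing with the injection $\iota_K$. Finally, $X$ is pure and agrees with a matching at the generic point of each plane, so it is admissible.
\end{proof}

\subsection{Odd factorizations}

Fix $M\ge0$ and put
\[
\Lambda=\Q[c_0,\dots,c_M],\qquad \deg c_j=a^2q^{-4j-2},\qquad p(x)=\sum_jc_jx^{2j+1}.
\]

\begin{defn}
Let $A$ be a graded $\Lambda$-algebra. A \emph{factorization} over $A$ is a free graded $R_I\otimes A$-module with an $A$-linear operator $d$ of degree $a$ such that
\[
d\xi_i=-\xi_id,\qquad d^2=\sum_{i\in I}p(x_i).
\]
We require a basis lying in finitely many $a$-degrees. Factorizations up to homotopy form a triangulated category $\Tc_A$, with translation $a^{-1}$.
\end{defn}

We call $A$ \emph{monic of degree $N$} if $N\ge1$, $c_N$ is invertible in $A$, and $c_j=0$ in $A$ for $j>N$. The basic example is $A_N=\Q[c_N^{\pm1}]$, with all other $c_j$ zero. We abbreviate $\Tc=\Tc_\Lambda$ and $\Tc_N=\Tc_{A_N}$.

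Now let $A$ be $\Lambda$, or its quotient by some of the $c_j$. Setting all $c_j=0$ turns a factorization $F$ into a complex of $R$-modules, graded by $a$-degree. We write $H^i(F)$ for its cohomology. If this is a single module $B$ in degree $0$, then $F$ is a \emph{lift} of $B$.

\begin{lem}\label{lem-lift}
A finitely generated admissible module has a lift of finite rank. If $F,F'$ are lifts of $B,B'$, then $\Hom(F,F')=\Hom_R(B,B')$ and $\Hom(F,aF')=0$.
\end{lem}

\begin{proof}
This is the method of higher homotopies \cite{Ei}. Take a finite free resolution $(F,d_0)$ and solve for $d=d_0+d_1+\cdots$, with $d_r$ of degree $r$ in the $c_j$. Admissibility gives $d_1$. For $r\ge 2$ the obstruction lies in $\Ext^{2-2r}(B,B)\otimes A=0$.

For the second claim, filter the Hom complex by powers of the ideal $(c_0,\dots,c_M)$. The filtration is finite in each $a$-degree. The $r$-th graded piece has cohomology made of the groups $\Ext^i(B,B')$, placed in degree $i+2r$. For $r\geq1$ these degrees are at least $2$.
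\end{proof}

Lifts are therefore unique, and we denote a module and its lift by the same letter. Short exact sequences give triangles.

For two legs $i,j$, put $e=\xi_i-\xi_j$ and $g=(p(x_i)+p(x_j))/(x_i+x_j)$. Note that $e^2=x_i+x_j$. The \emph{gluing} of $F$ along these legs is the following factorization on the remaining legs:
\begin{equation}\label{eq-glue}
\gl F=F\oplus a^{-1}qF,\qquad d(f_0,f_1)=(df_0+ef_1,\ df_1-egf_0).
\end{equation}
Gluings commute with one another, with cones and with base change. The map $(f_0,f_1)\mapsto(0,ef_0)$ is a null-homotopy of $x_i+x_j$. Formula \eqref{eq-glue} still makes sense if $F$ is free only over the remaining legs.

\begin{lem}\label{lem-glue}\hfill
\begin{enumerate}
\item If $e$ is injective on $F$ and $F/eF$ is free over the remaining legs, then the projection $\gl F\to F/eF$ is a homotopy equivalence.
\item Gluing an arc to a leg is naturally isomorphic to the identity functor.
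\item $\Hom(F'\otimes K_{ij},F)\cong\Hom(F',aq^{-1}\gl F)$, naturally.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The projection splits as a map of modules, and its kernel is contracted by $(ef,f_1)\mapsto(0,f)$.

(2) The lift of an arc has basis $b_0,b_1$, with $db_1=eb_0$ and $db_0=-egb_1$. It projects onto the module $K\otimes A$ with contractible kernel, and the projection splits over either leg. So we may glue $K\otimes A$ instead. Then (1) applies and the cokernel is $F$.

(3) Send $f$ to the pair $(f(-\otimes b_1),\,-f(-\otimes b_0))$.
\end{proof}

%#####################################################################
\section{Odd factorizations of plane graphs}\label{sec-graphs}
%#####################################################################

To a plane four-valent graph $\Gamma$ with legs we attach a factorization $F(\Gamma)$. Take a copy of $X$ for each vertex and an arc for each strand without vertices, and glue along the edges. Every half-edge has a dot, which acts on $F(\Gamma)$. By Lemma \ref{lem-Y}, the product of the generators is a distinguished vector of $H^0(F(\Gamma))$ for the trees and polygons considered below.

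For example, two vertices joined by one edge give a lift of a module $G$, which is filtered by nine distinct matchings. It is generated by $v\otimes v$, because $X$ is generated by $v$ over any three of its legs.

\subsection{Circles}

The circle $O$ is the gluing of the two ends of an arc. On the arc module we have $e\cdot\xi_1^k=(1-(-1)^k)\xi_1^{k+1}$ and $g=p'(x)$, where $x=x_1$. Hence
\begin{equation}\label{eq-circle}
O\simeq\Lambda y\oplus\Lambda[x]\theta\oplus\Lambda[x]\eta,\qquad xy=0,\qquad d\theta=xp'(x)\eta ,
\end{equation}
where $y,\theta,\eta$ have degrees $1$, $q$, $a^{-1}q$. Over a monic algebra of degree $N$, the circle is equivalent to the free module on $y,\eta,\dots,x^{2N}\eta$.

A closed graph is \emph{based} if one edge is marked. We glue the marked edge using $e=\xi_i+\xi_j$, and multiply the result by $aq^{-2}$. The same calculation shows that the based circle has homology
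\begin{equation}\label{eq-J}
J=\Lambda[x]/(p'(x))=\Q[x,c_1,\dots,c_M].
\end{equation}

\subsection{The finite part of a polygon}

For $1\le k\le3$, let $P_k$ be the factorization of a $k$-gon with two legs at each vertex, and let $P_0=O$. Each vertex has two planar smoothings. The smoothing $\alpha$ joins its two legs and leaves a $(k-1)$-gon. The smoothing $\beta$ opens the face. Let $E$ be the matching that joins the two legs at every vertex. Applying $\iota_\alpha$ or $\rho_\alpha$ at all the vertices gives maps
\[
q^kO\otimes E\xrightarrow{\ \iota\ }P_k\xrightarrow{\ \rho\ }q^{-k}O\otimes E .
\]
By \eqref{eq-dots}, $\pm\rho\iota$ is multiplication by a monic polynomial of degree $k$ in $x$, with coefficients in the dots of the legs. Define $U_k$ to be the kernel of the surjection $H^0(P_k)\to q^{-k}\Q[x]\theta\otimes E$ induced by $\rho$. In particular $U_0=\Q y$.

\begin{prop}\label{prop-polygon}
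The module $U_k$ is pure, with Hilbert series
\begin{equation}\label{eq-hilb}
\big((q^{-1}+1+q)^k-[k]\big)\big/(1-q)^k .
\end{equation}
It has a lift with a map to $P_k$ inducing the inclusion on $H^0$. Over a monic algebra of degree $N$, this map and $\iota$ give an isomorphism
\begin{equation}\label{eq-polygon}
P_k\cong U_k\oplus\bigoplus_{j=0}^{2N-k}q^k\,x^j\eta\otimes E .
\end{equation}
\end{prop}

\begin{proof}
Filter each $X$ by Lemma \ref{lem-X}, with $\alpha$ as the submodule. Only the all-$\alpha$ term contains a loop. So the cone of $\iota$ lifts an iterated extension of $3^k-1$ shifted matchings. Therefore $H^0(P_k)$ is an extension of that module by $q^k(\Q y\oplus\Q[x]\theta)\otimes E$, and the only other cohomology is $H^{-1}(P_k)=\iota(\Q[x]\eta\otimes E)$. This gives purity and \eqref{eq-hilb}.

Let $V\subset O$ be the $\Lambda$-span of $y,\eta,\dots,x^{k-1}\eta$, and consider the map $P_k\to q^{-k}(O/V)\otimes E$. It is surjective on $H^0$ with kernel $U_k$. It is bijective on $H^{-1}$, because $\pm\rho\iota$ is monic of degree $k$. So its fibre is a lift of $U_k$. Over a monic algebra, $O/V$ is equivalent to the free module on $x^k\eta,\dots,x^{2N}\eta$. The summands $\iota(x^j\eta\otimes E)$ with $j\le 2N-k$ then split the triangle.
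\end{proof}

\subsection{Decomposing the finite parts}

By Lemma \ref{lem-X}, the maps $\iota$ and $\rho$ at a single vertex preserve finite parts. For example, we get $\iota_\alpha\colon qU_{k-1}\otimes K\to U_k$ and $\rho_\alpha\colon U_k\to q^{-1}U_{k-1}\otimes K$. The distinguished vector $v^{\otimes k}$ lies in $U_k$, and defines a map $\varphi\colon q^{-k}Y_k\to U_k$.

\begin{lem}\label{lem-straight}
Let $k=2$ or $3$, and consider the matching obtained by going straight through every vertex of the $k$-gon. Let $\kappa$ be the function field of its plane, and map the dots of all half-edges to $\kappa$ by following the strands. Then $v^{\otimes k}$ is nonzero in $H^0(P_k)\otimes\kappa$.
\end{lem}

\begin{proof}
The polygon is obtained by gluing two adjacent legs of one $X$ to a cyclic module $B$, equal to $X$ or $G$. Over $\kappa$ each $X$ becomes $K_\times$, so $B\otimes\kappa$ and $H^0(P_k)\otimes\kappa$ both have dimension $2^k$. The variables $\xi,\xi'$ of the two glued legs of $X$ have algebraically independent squares in the rational function field $\kappa$. So they generate a quaternion division algebra, and $v$ generates the four-dimensional space $X\otimes\kappa$ over it. The gluing relations move $\xi$ and $\xi'$ onto $B$. Hence $b\mapsto b\otimes v$ maps $B\otimes\kappa$ onto $H^0(P_k)\otimes\kappa$, and is bijective.
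\end{proof}

Number the legs of the triangle so that its vertices carry $\{1,2\}$, $\{3,4\}$, $\{5,6\}$. For adjacent legs $i,j$, write $X_{ij}$ for $K_{ij}\otimes X$, where $X$ uses the other four legs. Cyclic graded modules are bricks.

\begin{prop}\label{prop-U}
There are isomorphisms
\[
U_1\cong q^{-1}K\oplus qK,\qquad U_2\cong q^{-1}X\oplus E\oplus qX,\qquad U_3\cong Y\oplus X_{12}\oplus X_{34}\oplus X_{56}.
\]
Each map in the following table, taken at any one vertex of the $k$-gon, induces an isomorphism on $\mu_B$. In the last column $i,j$ are the legs at that vertex.
\[
\begin{array}{c|cc|ccc|c}
k&1&1&2&2&2&3\\ \hline
B&qK&q^{-1}K&qX&E&q^{-1}X&X_{ij}\\
\text{maps}&\iota_\alpha,\iota_\beta&\rho_\alpha,\rho_\beta&\iota_\beta&\iota_\alpha,\rho_\alpha&\rho_\beta&\iota_\alpha,\rho_\alpha
\end{array}
\]
\end{prop}

\begin{proof}
In each case the two sides have the same Hilbert series, by \eqref{eq-hilb}. So it is enough to construct injections.

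\emph{The monogon.} Both $\rho_\alpha\varphi$ and $\rho_\beta\varphi$ are isomorphisms. The map $\iota_\beta$ lands in $\ker\rho_\alpha$, and is injective since $\rho_\beta\iota_\beta=\pm2x_1$. The map $\iota_\alpha$ lands in $\ker\rho_\beta$, and is injective since $\rho_\alpha\iota_\alpha y=\pm x_1y$.

\emph{The bigon.} We use a prime for maps at the second vertex. Let $\psi\colon E\to U_2$ be $\iota_\alpha$ composed with the map $\varphi$ of the remaining monogon. We claim that
\[
(\varphi,\psi,\iota'_\beta)\colon q^{-1}X\oplus E\oplus qX\to U_2
\]
is injective. The map $\iota_\beta'$ is injective, because $\rho'_\beta\iota'_\beta$ is the difference of two dots, a nonzerodivisor on $X$. At the generic point of a plane, each of the three summands is simple or zero. The following maps show that their images are independent.
\begin{itemize}
\item On the plane of $E$, the map $\rho_\beta\rho'_\alpha$ kills $\psi$ and $\iota'_\beta$ but not $\varphi$. The map $\rho_\alpha\rho'_\alpha$ kills $\iota'_\beta$ but not $\psi$.
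\item On the plane of $K_\times$, the map $\rho_\beta$ kills $\iota'_\beta$, since the composite factors through a planar matching. It does not kill $\varphi$.
\item On the third plane, the map to $H^0(P_2)\otimes\kappa$ kills $\iota'_\beta$. It does not kill $\varphi$, by Lemma \ref{lem-straight}.
\end{itemize}
This proves the claim. The remaining table entries hold because $\rho_\beta\varphi$ is an isomorphism and $\rho'_\alpha\psi$ is the split injection $\iota_\alpha$ of the monogon.

Let $x$ be the dot on an internal edge of the bigon. By \eqref{eq-dots}, the map $x\varphi\colon qX\to U_2$ is the sum of $\pm\iota'_\beta$, a map factoring through $E$, and a map factoring through $q^{-1}X$. Hence
\begin{equation}\label{eq-xphi}
\mu_{qX}(x\varphi)\ne0 .
\end{equation}

\emph{The triangle.} At the vertex with legs $i,j$, the composite $\rho_\alpha\iota_\alpha\colon q\,U_2\otimes K\to q^{-1}U_2\otimes K$ equals $\pm x\pm x_i$. By \eqref{eq-xphi} it is invertible on $\mu_{X_{ij}}$. So the three non-isomorphic bricks $X_{12},X_{34},X_{56}$ split off $U_3$. The vector $v^{\otimes3}$ has degree $q^{-3}$, so it lies in the complement. It remains to show that $\varphi\colon Y\to U_3$ is injective.

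The three maps $\rho_\beta$ send $v^{\otimes3}$ to generators of the three rotations of $G$. Their supports contain all of the fifteen planes except that of the antipodal matching. Lemma \ref{lem-straight} supplies that plane. So the image of $\varphi$ has multiplicity at least $15\cdot 8$ in dimension three. This is the multiplicity of $Y$. The kernel therefore has smaller dimension, and it vanishes by Lemma \ref{lem-Y}(2).
\end{proof}

\begin{cor}\label{cor-parity}
Let $A$ be monic, and let $\Gamma$ be a plane graph with $n$ vertices and two legs. Then $F(\Gamma)$ is a summand of a finite sum of shifts of $K$, all of parity $n$. For a closed graph, the homology of $F(\Gamma)$ is a finitely generated projective $A$-module of parity $n$. If the graph is based, it is a projective module over $A[x]/(p'(x))$.
\end{cor}

\begin{proof}
We may treat the connected components separately, and we induct on $n$. By Propositions \ref{prop-polygon} and \ref{prop-U}, a monogon or bigon face can be replaced by a sum of smaller graphs, with shifts of the correct parity. A triangular face is $Y$ plus such a sum. Since $Y$ is invariant under rotation, the assertion is unaffected by flipping a triangle.

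If $n>0$, the strands of the graph bound an embedded monogon or bigon. Steinitz's lemma says that an innermost one can be turned into a face by flipping triangular faces; see \cite[Section 13.1]{Gr} and \cite[Section 1]{HS}. The case $n=0$ follows from \eqref{eq-circle} and \eqref{eq-J}.
\end{proof}

%#####################################################################
\section{Proof of the Reidemeister relations in large rank}\label{sec-moves}
%#####################################################################

To a crossing we attach the complex \eqref{eq-crossing}, placed in $t$-degrees $1,0,-1$. Here $K$ joins each end of the upper strand to the next leg counterclockwise. Thus $K'$ is the oriented smoothing of a positive crossing. Gluing these complexes gives a complex $F(\tau)$ over $\Tc_A$ for every tangle diagram $\tau$. In this section we work over $\Tc_N$, with $N$ large.

\subsection{Bricks}

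Let $\Pi$ denote the shift $a^{-1}q^{2N+1}$. Multiplication by $c_N$ gives $\Pi^2\cong\mathrm{id}$. Formula \eqref{eq-polygon} becomes
\[
P_k\cong U_k\oplus[2N+1-k]\,\Pi E .
\]

\begin{lem}\label{lem-bricks}
There is an $N_0$ with the following property. Let $N\ge N_0$, and let $B,B'$ be modules with at most six legs, chosen among the matchings, $X$, $X\otimes K$, $G$ and $Y$. Then for $s\ge-3$,
\[
\Hom_{\Tc_N}(B,q^sB')=\Hom_R(B,q^sB'),\qquad \Hom_{\Tc_N}(B,\Pi q^sB')=0 .
\]
In particular, the objects $q^sB$ and $\Pi q^sB$ are pairwise non-isomorphic bricks.
\end{lem}

\begin{proof}
Write $\Pi\cong aq^{-2N-1}$, so that only maps of $q$-degree at most $2N+4$ are involved. The Hom complex of two finite free resolutions is bounded below in $q$-degree, independently of $N$. The element $c_N^{-1}$ has $q$-degree $4N+2$. So for large $N$ no negative power of $c_N$ can occur, and Lemma \ref{lem-lift} over $\Q[c_N]$ applies. The last statement follows because our modules are cyclic, with generators in $q$-degrees between $-3$ and $0$.
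\end{proof}

From now on $N\ge N_0$.

\begin{lem}\label{lem-mu}
On $\mu_{q^sB}$, the maps $\iota$ and $\rho$ at a vertex of a polygon act as their restrictions to the finite parts. On $\mu_{\Pi q^sE}$, the map $\iota_\alpha$ is surjective and $\rho_\alpha$ is injective.
\end{lem}

\begin{proof}
The cone of $\iota\colon q^k\Lambda[x]\eta\otimes E\to P_k$ is a lift of $H^0(P_k)$. Consider a map from a lift of finite rank to $P_k$ which vanishes on $H^0$. By Lemma \ref{lem-lift} it factors through finitely many of the objects $x^j\eta\otimes E$, and these are shifts of $\Pi E$. This proves the first claim.

For the second, use the summands $x^j\eta$ in \eqref{eq-polygon}. On their multiplicity spaces, $\iota_\alpha$ sends $x^j\eta$ to $\pm x^j\eta$, and $\rho_\alpha$ sends it to $\pm x^{j+1}\eta$.
\end{proof}

\subsection{The first two moves}

\begin{prop}\label{prop-R12}
A positive kink is homotopy equivalent to $(at)^{-1}K$, and a negative kink to $at\,K$. The second Reidemeister move preserves the homotopy type of $F(\tau)$.
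\end{prop}

\begin{proof}
We compute each $H(\mu_B)$ from Proposition \ref{prop-U} and Lemma \ref{lem-mu}. The two kinks are
\[
qK\to P_1\to q^{-1}O\otimes K,\qquad qO\otimes K\to P_1\to q^{-1}K .
\]
In both, the finite parts cancel. In the first, $q^{-1}\eta\otimes K=a^{-1}K$ survives. In the second, $qx^{2N}\eta\otimes K\cong aK$ survives.

Let $E'$ be the planar matching of four legs other than $E$. The diagram of the second move gives the complex
\[
q^2E\to q(P_1{\otimes}K\oplus X)\to P_2\oplus O{\otimes}E\oplus E'\to q^{-1}(P_1{\otimes}K\oplus X)\to q^{-2}E .
\]
The copies of $q^{\pm1}X$ and $q^{\pm2}E$ cancel in pairs, by $\iota_\beta$ and $\rho_\beta$. The multiplicities of $E$ in the three middle terms are $1,2,1$. Those of $\Pi E$ are $q[2N]$, $[2N-1]+[2N+1]$ and $q^{-1}[2N]$. In both cases the first map is injective, by $\rho_\alpha$, and the second is surjective, by $\iota_\alpha$. Both sequences are exact by a dimension count. Only $E'$ survives.
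\end{proof}

Consequently, gluing on a braid is an autoequivalence of the homotopy category of complexes over $\Tc_N$.

\subsection{The third move}

\begin{prop}\label{prop-slide}
Sliding a strand over a vertex preserves the homotopy type.
\end{prop}

\begin{proof}
Let $C$ be the complex of a triangle in which the vertex with legs $5,6$ is a copy of $X$, and the strand from leg $1$ to leg $4$ passes over at the other two vertices. Rotating it by three legs gives a complex $C'$. We must show that $C\simeq C'$.

Let $G$ have vertices with legs $\{1,2,3\}$ and $\{4,5,6\}$. Let $G'$ have vertices with legs $\{2,3,4\}$ and $\{5,6,1\}$. Omitting the extra arcs beside $P_1$ and $P_2$, the complex $C$ is
\[
q^2X_{12}\to q(P_2\oplus G)\to P_3\oplus P_1\oplus X_{23}\to q^{-1}(P_2\oplus G')\to q^{-2}X_{34}.
\]
By Proposition \ref{prop-U}, the shifts of $X_{12}$ and $X_{34}$ cancel in pairs, and so do the copies of $q^{\pm1}E$. The multiplicities of $\Pi E$ are $q[2N-1]$, $[2N-2]+[2N]$ and $q^{-1}[2N-1]$. They cancel as before. So $C$ is equivalent to a minimal complex
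\[
Z=\Big(qG\xrightarrow{\ f\ }Y\oplus X_{23}\oplus X_{56}\xrightarrow{\ \pi\ }q^{-1}G'\Big).
\]
The terms are invariant under the rotation. Hence $C'$ is equivalent to a complex $Z'$ with the same terms and with maps $f',\pi'$. All of these are module maps, by Lemma \ref{lem-bricks}.

The following two facts hold for both $Z$ and $Z'$.
\begin{enumerate}
\item[(a)] $Z$ is indecomposable, and $\Hom(Z,tZ)=0$. Indeed, $C$ is obtained from $X\otimes K$ by gluing on a braid.
\item[(b)] $\Hom(X_{23},Z)=\Hom(X_{56},Z)=0$. Indeed, gluing the legs $2,3$ or $5,6$ of $C$ gives $P_1\otimes K$, by \eqref{eq-polygon} and the second move. The object $aq^{-1}P_1$ is a sum of copies of $q^sK$ and $\Pi q^sK$ with $s\ge1$. Now apply Lemmas \ref{lem-glue}(3) and \ref{lem-bricks}.
\end{enumerate}
A nonzero map from $X_{23}$ or $X_{56}$ to $qG$ would be surjective, since these modules are generated in the same degree. Their supports forbid this. So (b) says that no nonzero map from $X_{23}$ or $X_{56}$ lands in $\ker\pi$.

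Each component of $\pi$ lies in a one-dimensional space. For $\pi_Y$ this holds because $Y$ and $q^{-1}G'$ are generated in the same degree. For $\pi_{23}$, note that $q^{-1}G'$ contains $X_{23}$, and that $x_2+x_3$ is injective on the quotient. The case of $\pi_{56}$ is the same.

By (b), $\pi_{23}$ and $\pi_{56}$ are nonzero, hence injective. The components $f_{23}$ and $f_{56}$ are zero or surjective. If $\pi_Y$ were zero, then $\pi f=0$ would force $f_{23}=f_{56}=0$, as $X_{23}$ and $X_{56}$ have different supports. This would contradict (a). After rescaling we may therefore assume that $\pi'=\pi$.

Now $(f',0)$ is a chain map $Z\to tZ$, and it is null-homotopic by (a). So there are scalars $\lambda,\lambda'$ and an endomorphism $h$ of the middle term with $f'=hf-\lambda f$ and $\pi(h-\lambda')=0$. The map $h-\lambda'$ vanishes on $X_{23}\oplus X_{56}$ by (b). For degree reasons it acts on $Y$ by a scalar, and this scalar is zero since $\pi_Y\ne0$. Thus $f'=(\lambda'-\lambda)f$. Finally $f'\ne0$ by (a), so $Z'\cong Z$.
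\end{proof}

\begin{prop}\label{prop-R3}
The third Reidemeister move preserves the homotopy type of $F(\tau)$.
\end{prop}

\begin{proof}
Conjugate by the three-strand braid in which one strand passes over the other two. This is a triangulated autoequivalence. By Propositions \ref{prop-R12} and \ref{prop-slide}, it carries the three terms of a crossing on strands $1,2$ to the corresponding terms on strands $2,3$. So it carries the crossing to a complex with those terms and with two nonzero maps. Each map is unique up to a scalar, by the arguments given for $\pi_{23}$ and $\pi_Y$.
\end{proof}

%#####################################################################
\section{Kauffman homology}\label{sec-kauffman}
%#####################################################################

Let $D$ be a link diagram, possibly based. Each term $F(\Gamma)$ of $F(D)$ has $d^2=0$. Taking its homology over $\Lambda$ gives a module $H_M(\Gamma)$, and these form a complex $C_M(D)$. The terms are finitely generated over $\Sc\otimes\Lambda$, where $\Sc$ is the polynomial ring in the dots of all half-edges.

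By \eqref{eq-dots}, the maps $\rho_K$ and $\iota_{K'}$ give a null-homotopy of $x_1+x_3$ on a crossing. So any two dots on the same component of the link are $\Sc\otimes\Lambda$-linearly homotopic, up to sign.

\subsection{Changing the potential}

\begin{lem}\label{lem-stable}
There is a number $b$, depending on $D$, such that for $M\ge b$
\[
C_M(D)\cong C_b(D)\otimes\Q[c_{b+1},\dots,c_M]
\]
as complexes of $\Sc[c_{b+1},\dots,c_M]$-modules. Hence for $M>b$, the element $c_M$ is injective on $C_M(D)$ and on its homology. The quotients are $C_{M-1}(D)$ and its homology.
\end{lem}

\begin{proof}
Let $b+1$ be the number of half-edges. Write the remainder of $p(\zeta)$ modulo $\zeta\prod_h(\zeta^2-x_h^2)$ as $\sum_{j\le b}c'_j\zeta^{2j+1}$. Let $\gamma$ be the $\Sc$-algebra automorphism of $\Sc\otimes\Lambda$ which sends $c_j$ to $c_j'$ for $j\le b$ and fixes the other $c_j$. It carries each value $p(x_h)$ for the parameter $b$ to the corresponding value for $M$.

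Before gluing, $F(D)$ is a complex of lifts. By Lemma \ref{lem-lift}, its version for $M$ is the base change along $\gamma$ of its version for $b$. The gluings depend on $p$ only through the values $p(x_h)$.
\end{proof}

\begin{lem}\label{lem-special}
For $1\le N\le M$, the complex $H_M(\Gamma)\Lo_\Lambda A_N$ has no higher homology. It equals the homology of $F(\Gamma)$ over $A_N$.
\end{lem}

\begin{proof}
Localize $\Sc\otimes\Lambda$ at a prime which contains the $c_j$ for $j\ne N$, but not $c_N$. Reduce $F(\Gamma)$ modulo these $c_j$, one at a time. The last reduction has homology of a single parity, by Corollary \ref{cor-parity}. By the long exact sequences and Nakayama's lemma, so does every earlier one. Hence the $c_j$ form a regular sequence on $H_M(\Gamma)$, with the stated quotient.
\end{proof}

\subsection{Definition and invariance}

Let $D$ be based and oriented, with writhe $\wri(D)$. Let $x$ be a dot on the marked edge, and take $M>b$. By Corollary \ref{cor-parity}, $p'(x)$ kills $C_M(D)[c_M^{-1}]$. By Lemma \ref{lem-stable} it kills $C_M(D)$. So $C_M(D)$ is a complex of modules over the polynomial ring $J$ of \eqref{eq-J}.

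\begin{defn}
The \emph{Kauffman homology} of $D$ is
\[
\Hc(D)=(at)^{\wri(D)}H\big(C_M(D)\Lo_J\Q\big).
\]
For $1\le N\le M$, we define $\Hc_N(D)$ by the same formula, but with $c_N$ acting on $\Q$ as $1$ and with $a=q^{2N+1}$.
\end{defn}

Both are independent of $M\gg0$, by Lemma \ref{lem-stable}.

\begin{prop}\label{prop-invariance}
If $D,D'$ differ by a Reidemeister move away from the marked edge, then $(at)^{\wri(D)}C_M(D)$ and $(at)^{\wri(D')}C_M(D')$ are quasi-isomorphic for $M\gg0$. The quasi-isomorphisms are linear over $\Lambda$ and over the dots outside the move.
\end{prop}

\begin{proof}
It suffices to replace a tangle $\tau$ by a crossingless tangle $K_\tau$, where $\tau$ is a kink, a pair of cancelling crossings, or the six-crossing braid expressing a third move. Normalize the kinks by their writhe. By Section \ref{sec-moves}, $F(\tau)\simeq K_\tau$ over $\Tc_N$ for $N\ge N_0$. Let
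\[
\mathbf H_M=\bigoplus_{r,s}\Hom(a^rq^sK_\tau,F(\tau)),
\]
computed for complexes over $\Tc$ up to homotopy. By Lemma \ref{lem-glue}(3), this is a shift of a homology group of $C_M$ for the closure of $\tau$ by $K_\tau$. So $\mathbf H_M\cong\mathbf H_b\otimes\Q[c_{b+1},\dots,c_M]$.

Take $M=N$ large, and give $a^rq^s$ the \emph{weight} $(2N+1)r+s$. Then $c_N$ has weight zero and the other $c_j$ have positive weight. By Corollary \ref{cor-parity} and Nakayama's lemma, $\mathbf H_N[c_N^{-1}]$ is free over $\Lambda[c_N^{-1}]$. Its reduction to $A_N$ is the graded endomorphism ring of $K_\tau$. By \eqref{eq-circle}, that ring has nonnegative weights, and its weight zero part is $A_N\cdot\mathrm{id}$.

So for every large $N$, the module $\mathbf H_b$ has nonnegative weights and is nonzero in weight zero. The first property forces $r\ge0$ throughout $\mathbf H_b$. By finite generation, $s+(2b+1)r$ is bounded below on $\mathbf H_b$. For large $N$, weight zero therefore means $r=s=0$.

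Choose $f\in\mathbf H_M$ of degree $a^0q^0$ with nonzero image in $\mathbf H_b$. By the above, $f$ is a homotopy equivalence over $A_M$ and over $A_{M-1}$. Let $f_*$ be the induced map on the homology of $C_M$ for the two link diagrams. By Nakayama's lemma, $f_*$ is bijective after inverting $c_M$, and its reduction modulo $c_M$ is bijective after inverting $c_{M-1}$. By Lemma \ref{lem-stable}, $f_*$ and its reduction are then injective. So the cokernel of $f_*$ is both $c_M$-torsion and $c_M$-torsion free, and it vanishes.
\end{proof}

\subsection{Comparison with matrix factorizations}

Set $c_N=1$ and $a=q^{2N+1}$, and let the other $c_j$ be zero. Khovanov and Rozansky \cite{KR3} use matrix factorizations of $\sum_i(x_iy_i^2+x_i^{2N+1})$, where $\deg y_i=q^{2N}$. Legs are glued by imposing $x_i+x_j=y_i+y_j=0$, and an arc is the Koszul factorization of these two linear forms. Between two different matchings of four legs, the graded Hom space is the Jacobi algebra of $xy^2+x^{2N+1}$, with its generator, the saddle, in degree $q^{2N}$.

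Their crossing, in our conventions for shifts, is a complex $qK\to X'\to q^{-1}K'$ arising from two triangles
\begin{equation}\label{eq-conv}
qK\to X'\to Q\to,\qquad K_\times\to Q\to q^{-1}K'\to,
\end{equation}
whose connecting maps out of $K'$ and $K_\times$ are nonzero multiples of saddles. This determines the complex. Indeed, the saddle out of $K_\times$ has at most one extension to $Q$, as there are no maps from $K'$ to $K$ of degree $q^{2N-1}$. For the same reason, if a connecting map in \eqref{eq-conv} were zero, then $qK\to X'$ or $X'\to q^{-1}K'$ would split.

\begin{prop}\label{prop-KR}
Cut $D$ open at the marked edge. The Khovanov--Rozansky complex of the resulting tangle is a complex of sums of shifted arcs. The homology of its complex of multiplicity spaces, normalized by the writhe, is $\Hc_N(D)$.
\end{prop}

\begin{proof}
For a factorization $F$ on $2n$ legs, put $\Phi(F)=q^{-n}F[y_1,\dots,y_{2n}]$, with differential $d+\sum y_i\xi_i$. This is the usual Koszul duality functor. It produces a matrix factorization of the required potential, and respects triangles and tensor products.

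On an arc module, with basis $1,\xi_1$ over $\Q[x_1,x_2]/(x_1+x_2)$, the operator $\sum y_i\xi_i$ has entries $y_1+y_2$ and $x_1(y_1-y_2)$. So $\Phi(K)$ is the stabilization of the cyclic module killed by $x_1+x_2$ and $y_1+y_2$. This is the Koszul arc.

Gluing two legs of $\Phi(F)$ in the commutative sense gives $(F/e^2F)[y]$, with $ye$ as a term of the differential; we suppress the other $y_i$. The subfactorization $eF/e^2F$ is isomorphic to $q\,F/eF$. The quotient is the cone of a map $(F/eF)[y]\to y\,(eF/e^2F)[y]$. That map has leading term $ye$, so it is bijective. By Lemma \ref{lem-glue}(1), $\Phi$ therefore commutes with gluing.

Lemma \ref{lem-X} gives triangles \eqref{eq-conv} for $X'=\Phi(X)$. Neither map splits. Otherwise $q^{\pm1}O\otimes K$ would be a summand of $P_1$ after applying $\Phi$, and this is excluded by the degrees in \eqref{eq-polygon}. So $\Phi$ carries our complex to that of \cite{KR3}.

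By Corollary \ref{cor-parity} and the Krull--Schmidt property, the terms of the cut-open complex are sums of shifted arcs. Taking the based closure and reducing modulo $x$ replaces each term by its multiplicity space. By Lemma \ref{lem-special} and freeness over $\Q[x]/(x^{2N})$, this computes $\Hc_N(D)$.
\end{proof}

\begin{prop}\label{prop-so4}
The Poincar\'e polynomial of $\Hc_1(D)$ is the square of that of reduced rational Khovanov homology.
\end{prop}

\begin{proof}
Extend scalars to $\mathbb C$. A linear substitution turns $xy^2+x^3$ into $u^3+\bar u^3$. Consider the $\mf{sl}_2$ theory of \cite{KR1}, which has potential $u^3$. On the hyperplane $\sum u_i=0$, the zero set of $\sum_{i=1}^4u_i^3$ is the union of the three planes. The wide edge is the coordinate ring of two of them, so it is stably a shift of the third. Hence the $\mf{sl}_2$ crossing is a saddle $qK\to K'$ with cone $q^{-1}K_\times$.

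Tensor the crossing for $u$ with the crossing for $\bar u$, and shift by $q^{-1}$. We get a three-term complex with ends $qK$ and $q^{-1}K'$, whose total object is $K_\times$. So it fits into triangles \eqref{eq-conv}. Neither map splits, since all components join non-isomorphic bricks. It is therefore the crossing for $N=1$.

By Proposition \ref{prop-KR}, $\Hc_1(D)$ is the tensor square of reduced $\mf{sl}_2$ homology. The latter is reduced Khovanov homology \cite{KR1,Hu}. After the writhe shift, the oriented and unoriented smoothings of a crossing of sign $\pm$ have weights $q^{\pm1}$ and $(q^2t)^{\pm1}$ in each factor. This is the standard normalization.
\end{proof}

\subsection{Summary}

\begin{thm}\label{thm-basic}
The spaces $\Hc$ and $\Hc_N$ are invariants of oriented links with a marked component. The Euler characteristic of $\Hc$ is the Kauffman polynomial, normalized to be $1$ on the unknot.

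For a knot $L$, the space $\Hc(L)$ is finite-dimensional. For each $N\ge1$ it carries a differential with homology $\Hc_N(L)$, whose components have degrees $(a^{-2}q^{4N+2})^rt^{-1}$ with $r\ge1$. In particular, $\Hc_N(L)=\Hc(L)|_{a=q^{2N+1}}$ for $N\gg0$.
\end{thm}

\begin{proof}
Invariance follows from Proposition \ref{prop-invariance}, since diagrams on the sphere can be related by moves avoiding the marked edge. By \eqref{eq-crossing}, the Euler characteristic before the writhe shift satisfies
\[
\chi(D_+)-\chi(D_-)=(q-q^{-1})(\chi(D_0)-\chi(D_\infty)).
\]
A positive kink multiplies it by $-a^{-1}$. These rules define the Dubrovnik form of the Kauffman polynomial \cite{Ka}.

The space $\Hc(L)$ is finitely generated over $\Sc$. For a knot every dot acts on it as $\pm x=0$, so it is finite-dimensional. A minimal free model of $C_M(D)\Lo_J\Q[c_N]$ has the form $\Hc(L)\otimes\Q[c_N]$, with differential divisible by $c_N$. Now set $c_N=1$.
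\end{proof}

%#####################################################################
\section{The differential to HOMFLY-PT homology}\label{sec-homfly}
%#####################################################################

In this section $D$ is a based diagram of a knot $L$, presented as the closure of a braid on $s$ strands.

\subsection{The oriented complex}

At a crossing, let $\Rs$ be the coordinate ring of the plane of the oriented smoothing. Let $\Bs$ be the coordinate ring of the union of this plane with that of $K_\times$. After changing the signs of the incoming dots, $\Rs$ is the diagonal bimodule and $\Bs$ is the elementary Soergel bimodule.

Stabilize these modules for the potential $\sum p(x_i)$ over $\Lambda$. Form the Rouquier complexes $\Bs\to\Rs$ and $\Rs\to\Bs$, with $\Bs$ in $t$-degree zero. Glue them with the Koszul factorizations of $(x_i+x_j,-g)$, and take homology termwise. We obtain the complex $C^{\rm or}_M(D)$ of \cite{KR1,Ra} for the potential $p$.

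When all $c_j$ vanish, the homology of a resolution $\Gamma$ is the Hochschild homology $\HH_*(\Gamma)$ of its Soergel bimodule. The homology of the resulting complex is unreduced HOMFLY-PT homology \cite{KR2,Kh}. We place the contribution of $\HH_{s-i}$ in $t$-degree $k$ in degree
\begin{equation}\label{eq-regrade}
(at)^{\wri(D)}\,a^{1-s+2i}\,t^{k+i}.
\end{equation}
For a knot the exponent of $a$ is even. We use two known facts.
\begin{itemize}
\item For a knot, unreduced HOMFLY-PT homology is a free $\Q[x]$-module. Its rank, graded by $a$ and $t$, is $1+a^2t$ times the Poincar\'e polynomial of the reduced theory \cite[Section 2]{Ra}.
\item For a potential $x^{n+1}$ with $n\ge1$, the induced differential on $\HH_*(\Gamma)$ has homology only in the top degree $s$ \cite[Section 5]{Ra}.
\end{itemize}

\begin{lem}\label{lem-oriented}
For $M\gg0$, the homology of $a(at)^{\wri(D)}C_M^{\rm or}(D)\Lo_\Lambda\Q$ is unreduced HOMFLY-PT homology, graded by \eqref{eq-regrade}.
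\end{lem}

\begin{proof}
Filter the factorization of $\Gamma$ by powers of $(c_0,\dots,c_M)$. The first page of the spectral sequence is $\HH_*(\Gamma)\otimes\Lambda$, with a differential linear in the $c_j$. By the second fact and Nakayama's lemma, its homology below the top degree is $c_M$-torsion. The substitution $\gamma$ of Lemma \ref{lem-stable} preserves the filtration, and shows that $c_M$ is injective on this homology. So the homology below the top degree vanishes.

Thus the first page is a minimal free resolution of the homology of $\Gamma$ over $\Lambda$, naturally in $\Gamma$. Its $\Tor_i$ with $\Q$ is $\HH_{s-i}(\Gamma)$, in $a$-degree $2i-s$. Since the $a$-degree determines $i$, the hyper-Tor spectral sequence of $C^{\rm or}_M(D)$ degenerates.
\end{proof}

\subsection{Localizing the odd complex}

For a half-edge $h$, let $\epsilon_h=1$ if it points out of its vertex, and $\epsilon_h=-1$ otherwise. Let $\widehat\Sc$ be the completion of $\Sc$ at the point $x_h=\epsilon_h$. It is flat over $\Sc$. Tensoring with it forgets the $q$-degree, but keeps the $a$-degree, the $t$-degree and the parity.

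\begin{prop}\label{prop-local}
$C_M(D)\otimes_\Sc\widehat\Sc\cong a\,C^{\rm or}_M(D)\otimes_\Sc\widehat\Sc$ as complexes of $a$-graded $\widehat\Sc\otimes\Lambda$-modules.
\end{prop}

\begin{proof}
Let $r_h\in\widehat\Sc$ be the square root of $\epsilon_hx_h$ with constant term $1$. The elements $\gamma_h=\xi_h/r_h$ anticommute, and $\gamma_h^2=\epsilon_h$. At a vertex, and also along an edge, they generate a split Clifford algebra. This is the endomorphism superalgebra of a spinor module. Dividing out the spinor module turns odd factorizations into ordinary matrix factorizations, and lifts into stabilizations.

Consider a crossing. The unoriented smoothing becomes zero, because $x_i+x_j$ is a unit on its arcs. The oriented smoothing becomes $\Rs$, and $K_\times$ becomes the coordinate ring $\Rs_\times$ of its plane. Let $X_0$ be the module corresponding to $X$. By Lemma \ref{lem-X}, we have $\ker\rho\cong\Rs_\times\cong X_0/\iota(\Rs)$ and $\iota\rho=x_1+x_3$.

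Choose $v_0\in X_0$ with $\rho(v_0)=1$. The cyclic module $X_0/\iota(\Rs)$ maps onto the nonzero module $\Rs/(x_1+x_3)$, and $v_0$ maps to $1$. As the ring is local, $v_0$ generates $X_0/\iota(\Rs)$. Also $\iota(1)=(x_1+x_3)v_0$. So $v_0$ generates $X_0$, and $X_0\cong\Bs$ by purity. The crossing complex has become the Rouquier complex.

Now consider an edge with $\epsilon_i=1$ and $\epsilon_j=-1$. Put $\psi=(\gamma_i-\gamma_j)/2$ and $\psi^*=(\gamma_i+\gamma_j)/2$. These are the two off-diagonal matrix units on the spinor module of the edge, and
\[
e=(r_i+r_j)\psi+(r_i-r_j)\psi^* .
\]
On the marked edge, $\psi$ and $\psi^*$ are exchanged. So \eqref{eq-glue} becomes the tensor product with a direct sum of two Koszul factorizations. One of them has the unit entry $r_i+r_j$, and is contractible. The other is isomorphic to that of $(x_i+x_j,-g)$, since $x_i+x_j=r_i^2-r_j^2$.

Finally, identify the product of the spinor modules of the vertices with that of the edges. This identification does not depend on the resolution, so it commutes with the differential. The factor $a$ comes from the shift at the marked edge.
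\end{proof}

\subsection{Main theorem on HOMFLY-PT homology}

\begin{thm}\label{thm-homfly}
For every knot $L$ there is a differential $\partial=\sum_{r\ge1}\partial_r$ on $\Hc(L)$, with $\deg\partial_r=q^{-2r}t^{-1}$. Its homology is isomorphic to the reduced HOMFLY-PT homology of $L$, as a vector space graded by $a$ and $t$. In particular, $\partial$ is acyclic in every odd $a$-degree.
\end{thm}

\begin{proof}
Let $C^x=(at)^{\wri(D)}C_M(D)\Lo_J\Q[x]$, where $c_1,\dots,c_M$ are set to zero. Its homology is finitely generated over $\Sc$. Every dot acts on it as $\pm x$, so it is finitely generated over $\Q[x]$. Hence $C^x$ has a minimal model $\Hc(L)\otimes\Q[x]$, with differential $\sum_{r\ge1}x^r\partial_r$. Setting $x=1$ gives $\partial$. The Poincar\'e polynomial of the homology of $\partial$ is the $(a,t)$-graded rank of $H(C^x)$ over $\Q[x]$.

In $J$, the element $c_0$ lies in the ideal $(c_1,\dots,c_M)$. So the homology of $(at)^{\wri(D)}C_M(D)\Lo_\Lambda\Q$ has $1+a^2t$ times this rank. Choose $x$ to be an outgoing dot. Then each $x_h$ acts on this homology as $\epsilon_hx$, so the rank can be computed after tensoring with $\widehat\Sc$. The same holds for the oriented complex. By Proposition \ref{prop-local} and Lemma \ref{lem-oriented}, the rank equals that of unreduced HOMFLY-PT homology. Dividing by $1+a^2t$ finishes the proof.
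\end{proof}

By Proposition \ref{prop-invariance}, the spectral sequence of $\partial$ for the $q$-filtration is itself a knot invariant.

%#####################################################################
\section{(A)symmetry}\label{sec-asym}
%#####################################################################

\subsection{A skein inequality}

Let $\sigma$ be a positive crossing, with oriented smoothing $K_0$ and unoriented smoothing $K_\infty$. For $\bullet\in\{0,\infty\}$, let $Z_\bullet$ be the cone of $x_1+x_3\colon qK_\bullet\to q^{-1}K_\bullet$, in $t$-degrees $1$ and $0$.

\begin{lem}\label{lem-skein}
The complex $F(\sigma)$ is an iterated extension of $F(\sigma^{-1})$, $t^{-1}Z_0$ and $Z_\infty$.
\end{lem}

\begin{proof}
Consider the chain maps
\[
qK_\infty\longrightarrow\big(X\to q^{-1}K_0\big)\longrightarrow\big(qK_0\to X\big)\longrightarrow q^{-1}K_\infty ,
\]
with $X$ in degree zero and with the identity of $X$ in the middle. Their cones are $F(\sigma)$, $Z_0$ and $tF(\sigma^{-1})$. The cone of the composite is $Z_\infty$. Apply the octahedral axiom twice.
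\end{proof}

Put $z=q^{-1}+qt$. For a diagram $D$ with $\ell$ components, start from $C_M(D)\Lo_J\Q$. Take the cone of one dot on each unmarked component, normalized like $Z_\bullet$. Write the Poincar\'e polynomial of the homology as $z^{\ell-1}P(D)$. Dots slide along components, so $P(D)$ is independent of the choices. By Proposition \ref{prop-invariance}, $(at)^{\wri(D)}P(D)$ is an invariant. For a knot it is the Poincar\'e polynomial of $\Hc$.

Lemma \ref{lem-skein} gives
\begin{equation}\label{eq-skein}
P(D_+)\le P(D_-)+t^{-1}zP(D_0)+zP(D_\infty).
\end{equation}
The inequality is coefficientwise after multiplying by $z^{\ell-1}$, where $\ell$ counts the components of $D_+$. It is an equality at $t=-1$. To see this, note that when a smoothing creates a component, the cone $Z_\bullet$ supplies the cone for that component. Every further cone of a dot multiplies the Poincar\'e polynomial by at most $z$.

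For a crossingless diagram, \eqref{eq-circle} and \eqref{eq-J} give Koszul resolutions. Indeed, $p'(x)$ and the elements $x_ip'(x_i)$ form a regular sequence when $M\ge\ell$. We obtain $P=\delta^{\ell-1}$, where
\[
\delta=1+(a^{-1}+at)/z .
\]

\subsection{The torus knot $T_{3,4}$}

\begin{lem}\label{lem-bound}
The space $\Hc(T_{3,4})$ lies in degrees $a^iq^j$ with $i\ge6$ and $j\ge-6$. The Poincar\'e polynomial of its $a^7$ part is at most
\begin{equation}\label{eq-bound}
\begin{split}
q^{-5}t^2&+q^{-3}(5t^3+5t^4)+q^{-1}(10t^4+15t^5+5t^6)\\
&+q(10t^5+15t^6+5t^7)+q^3(5t^6+5t^7)+q^5t^7,
\end{split}
\end{equation}
with equality at $t=-1$.
\end{lem}

\begin{proof}
We bound $P$ for closures of words in the braid generators $\sigma_i$ and the cup-cap tangles $E_i$. Write $s_i$ for $\sigma_i$ weighted by $at$. Then $s_iE_i=(at)^2E_i$, and \eqref{eq-skein} gives
\begin{equation}\label{eq-twist}
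s_i^n\le a^2t^2s_i^{n-2}+az\,s_i^{n-1}+(at)^{2n-1}z\,E_i .
\end{equation}
The two-strand closure of $s_1^n$ is therefore bounded by $\tau_n$, where
\[
\tau_0=\delta,\qquad \tau_1=1,\qquad \tau_n=a^2t^2\tau_{n-2}+az\tau_{n-1}+(at)^{2n-1}z .
\]
For $n\ge1$, $\tau_n$ has degree at most $n-1$ in $z$. Its lowest terms in $a$ are
\begin{align*}
\tau_2&=a(t^2z^{-1}+z)+a^2t^2+\cdots,\\
\tau_3&=a^2(2t^2+z^2)+a^3t^2z+\cdots,\\
\tau_4&=a^3(t^4z^{-1}+3t^2z+z^3)+a^4(t^4+t^2z^2)+\cdots,\\
\tau_5&=a^4(3t^4+4t^2z^2+z^4)+a^5(2t^4z+t^2z^3)+\cdots.
\end{align*}

The knot $T_{3,4}$ is the closure of $s_1^ns_2s_1^3s_2$ for $n=3$. For $n=1$ the closure is $T_{2,5}$. For $n=0$ it is the closure of $s_2^2s_1^3$, which \eqref{eq-twist} bounds by $\tau_2\tau_3$. The closure of $E_1s_2s_1^3s_2$ is an unknot of writhe one, by the relations $E_1\sigma_2\sigma_1=E_1E_2$ and $\sigma_1\sigma_2E_1=E_2E_1$. So its value is $(at)^4$. Two applications of \eqref{eq-twist} now bound the Poincar\'e polynomial of $\Hc(T_{3,4})$ by
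\[
a^2(t^2+z^2)\tau_5+a^3t^2z\,\tau_2\tau_3+a^8t^7z^2+a^9t^9z .
\]
This is divisible by $a^6$, and it is a polynomial of degree at most $6$ in $z$. The coefficient of $a^7$ is $t^2z^5+5t^4z^3+5t^6z$, which expands to \eqref{eq-bound}.
\end{proof}

\subsection{Main theorem on symmetry}

\begin{thm}\label{thm-asym}
The space $\Hc(T_{3,4})$ is zero in degree $a^7q^{-1}t^k$ for every $k$. It is nonzero in degree $a^7qt^5$. Hence the large rank limit of the reduced Khovanov--Rozansky $\mf{so}_{2N+2}$ homologies has no symmetry exchanging the degrees $a^iq^j$ and $a^iq^{-j}$.
\end{thm}

\begin{proof}
Let $V$ be the part of $\Hc(T_{3,4})$ in degree $a^7q^{-1}$. The differential of Theorem \ref{thm-basic} for $N=1$ preserves both $3i+j$ and the parity of $i$. By Lemma \ref{lem-bound}, $(7,-1)$ is the only possible degree with $i$ odd and $3i+j=20$. The differential lowers $i$, so it neither enters nor leaves $V$. Thus $V$ is a summand of the part of $\Hc_1(T_{3,4})$ in degree $q^{20}$.

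The reduced Khovanov homology of $T_{3,4}$ has Poincar\'e polynomial
\[
q^6+q^{10}t^2+q^{12}t^3+q^{12}t^4+q^{16}t^5 ;
\]
see for example \cite{DGR}. The coefficient of $q^{20}$ in its square is $t^4$. So $\dim V\le1$, by Proposition \ref{prop-so4}. By \eqref{eq-bound}, the Euler characteristic of $V$ is $10-15+5=0$. Therefore $V=0$.

By Theorem \ref{thm-homfly}, the $a^7$ part of $\Hc(T_{3,4})$ is acyclic for a differential which lowers $t$ by one. Since $V=0$, formula \eqref{eq-bound} shows that its classes of $t$-degree at most $4$ are exactly those of degree $q^{-5}$ or $q^{-3}$. They have Euler characteristic $1$, so they cannot all cancel among themselves. There must therefore be a class of $t$-degree $5$. By \eqref{eq-bound} and $V=0$, this class has degree $a^7qt^5$.
\end{proof}

\begin{rem}
Since $V=0$, the classes of degrees $a^7q^{-5}$ and $a^7q^{-3}$ span a direct summand for $\partial_1$. It has nonzero Euler characteristic, whereas HOMFLY-PT homology vanishes in odd $a$-degrees. So the homogeneous differential $\partial_1$ alone does not produce HOMFLY-PT homology, and the higher terms in Theorem \ref{thm-homfly} are needed.
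\end{rem}

\begin{thebibliography}{GHM}

\bibitem[BN]{BN} D.~Bar-Natan, \emph{Fast Khovanov homology computations}, J. Knot Theory Ramifications 16 (2007).

\bibitem[DGR]{DGR} N.~Dunfield, S.~Gukov and J.~Rasmussen, \emph{The superpolynomial for knot homologies}, Experiment. Math. 15 (2006).

\bibitem[Ei]{Ei} D.~Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

\bibitem[EKL]{EKL} A.~P.~Ellis, M.~Khovanov and A.~D.~Lauda, \emph{The odd nilHecke algebra and its diagrammatics}, arXiv:1111.1320.

\bibitem[EL]{EL} A.~P.~Ellis and A.~D.~Lauda, \emph{An odd categorification of $U_q(\mf{sl}_2)$}, Quantum Topol. 7 (2016), arXiv:1307.7816.

\bibitem[Go]{Go} B.~Gornik, \emph{Note on Khovanov link cohomology}, arXiv:math/0402266.

\bibitem[GHM]{GHM} E.~Gorsky, M.~Hogancamp and A.~Mellit, \emph{Tautological classes and symmetry in Khovanov--Rozansky homology}, arXiv:2103.01212.

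\bibitem[GOR]{GOR} E.~Gorsky, A.~Oblomkov and J.~Rasmussen, \emph{On stable Khovanov homology of torus knots}, Exp. Math. 22 (2013).

\bibitem[Gr]{Gr} B.~Gr\"unbaum, \emph{Convex polytopes}, second edition, Springer, 2003.

\bibitem[GW]{GW} S.~Gukov and J.~Walcher, \emph{Matrix factorizations and Kauffman homology}, arXiv:hep-th/0512298.

\bibitem[HS]{HS} J.~Hass and P.~Scott, \emph{Shortening curves on surfaces}, Topology 33 (1994).

\bibitem[Hu]{Hu} M.~C.~Hughes, \emph{A note on Khovanov--Rozansky $\mf{sl}_2$-homology and ordinary Khovanov homology}, J. Knot Theory Ramifications 23 (2014).

\bibitem[Ka]{Ka} L.~H.~Kauffman, \emph{An invariant of regular isotopy}, Trans. Amer. Math. Soc. 318 (1990).

\bibitem[KV]{KV} L.~H.~Kauffman and P.~Vogel, \emph{Link polynomials and a graphical calculus}, J. Knot Theory Ramifications 1 (1992).

\bibitem[Kh]{Kh} M.~Khovanov, \emph{Triply-graded link homology and Hochschild homology of Soergel bimodules}, Internat. J. Math. 18 (2007).

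\bibitem[KPV]{KPV} M.~Khovanov, K.~Putyra and P.~Vaz, \emph{Odd two-variable Soergel bimodules and Rouquier complexes}, arXiv:2205.12794.

\bibitem[KR1]{KR1} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008), arXiv:math/0401268.

\bibitem[KR2]{KR2} M.~Khovanov and L.~Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol. 12 (2008), arXiv:math/0505056.

\bibitem[KR3]{KR3} M.~Khovanov and L.~Rozansky, \emph{Virtual crossings, convolutions and a categorification of the $SO(2N)$ Kauffman polynomial}, arXiv:math/0701333.

\bibitem[OR]{OR} A.~Oblomkov and L.~Rozansky, \emph{Dualizable link homology}, arXiv:1905.06511.

\bibitem[Ra]{Ra} J.~Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. 19 (2015).

\bibitem[RW]{RW} D.~E.~V.~Rose and P.~Wedrich, \emph{Deformations of colored $\mf{sl}_N$ link homologies via foams}, Geom. Topol. 20 (2016).

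\end{thebibliography}

\end{document}
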